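\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\theoremstyle{plain}
\newtheorem*{teor*}{Theorem}
\newtheorem{teor}{Theorem}
\newtheorem*{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lema}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Multipliers and a converse to H\"ormander's theorem in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the weights in $\C^n$ with bounded Levi form, of any
signature, for which $\dbar u=f$ can be solved with weighted estimates in all
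degrees from $q$ on. We also characterize those for which $\dbar$ has closed
range on functions. As an application we describe the uniformly flat sampling
hypersurfaces of the Fock space, and we determine when the known density
condition for interpolation is necessary.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the equation $\dbar u=f$ in $\C^n$ and the weights that
allow it to be solved with estimates. Many sufficient conditions are known. We
look for one that is also necessary, for a single weight and with no
requirement on the constant in the estimate.

A \emph{weight} will be a smooth real function $\phi$ on $\C^n$ whose Levi
matrix $H\phi=(\partial^2\phi/\partial z_k\partial\bar z_l)$ is bounded. It need
not be plurisubharmonic. We put $\|f\|_\phi=\|fe^{-\phi}\|_2$, we call
$L^2_\phi$ the corresponding space of functions or forms, and $\F_\phi$ its
subspace of entire functions. We say that \emph{H\"ormander's estimate holds in
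degree} $j\ge1$ if every $\dbar$-closed $(0,j)$-form $f\in L^2_\phi$ equals
$\dbar u$ for some $u$ with $\|u\|_\phi\lesssim\|f\|_\phi$. The name comes from
the classical result, see \cite[Chapter~IV]{Hor}:

\begin{teor*}[H\"ormander]
If $H\phi\ge\varepsilon I$ for some $\varepsilon>0$, then H\"ormander's estimate
holds in every degree.
\end{teor*}

\begin{remark}
The notation $a\lesssim b$ stands for $a\le Cb$, and $a\simeq b$ for a bound in
both directions. The eigenvalues of a Hermitian matrix are
$\lambda_1\le\dots\le\lambda_n$, with $\lambda_0=-\infty$ and
$\lambda_{n+1}=+\infty$. We also use the \emph{basic estimate in degree}
$j\ge0$, which is
$\|f\|_\phi\lesssim\|\dbar f\|_\phi+\|\dbar^*f\|_\phi$ for test $(0,j)$-forms,
the adjoint being taken in $L^2_\phi$.
\end{remark}

No pointwise condition can be necessary, because a bounded change of $\phi$ does
not affect the estimates. In one variable Christ \cite{Christ} replaced it by a
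lower bound for the mass of $\Delta\phi$ on large disks, and obtained $L^p$
estimates when $\Delta\phi$ is doubling. Ortega-Cerd\`a \cite{OC} treated locally
doubling measures by means of \emph{multipliers}, holomorphic functions whose
modulus follows a prescribed weight. When $\Delta\phi\simeq1$, conditions on
such averages describe sampling and interpolation completely \cite{BO,OS}.

In several variables the theory has mostly been one-sided. Estimates under
pointwise hypotheses on $\lambda_q(H\phi)$ go back to Andreotti and Vesentini
\cite{AV}; for recent $L^p$ estimates with plurisubharmonic weights see
\cite{LWZ}. The necessary density conditions of \cite{Lin,GHOR} involve only the
determinant of $H\phi$. The converses to H\"ormander's theorem in \cite{DNWZ}
assume estimates, with controlled constants, for a whole family of weights. A
complete answer is available when $H\phi$ is constant. It is the counterpart of
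Mumford's index theorem for abelian varieties \cite[\S16]{Mum}: the basic
estimate fails in degree $j$ exactly when $\lambda_j\le0\le\lambda_{j+1}$. We
will show that a general weight is governed by the constant matrices that it
produces at large scales.

\begin{defi}
A Hermitian matrix $A$ is an \emph{asymptotic Levi form} of $\phi$ if there are
points $a_k$ and radii $R_k\to\infty$ such that $H\phi(a_k+R_kz)\to A$ in the
sense of distributions in the unit ball. The set of these matrices is denoted
by $\LL(\phi)$.
\end{defi}

This set is compact and non-empty, and it is unchanged by a bounded change of
$\phi$. If $H\phi$ is periodic, its only element is the mean of $H\phi$. Our
main result is the following.

\begin{teor}\label{main}
Let $\phi$ be a weight and $1\le q\le n$. The following are equivalent.
\begin{enumerate}
\item[(a)] H\"ormander's estimate holds in every degree $j\ge q$.
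\item[(b)] For every $j\ge q$ and $p\in[1,\infty]$, each closed $(0,j)$-form $f$
with $fe^{-\phi}\in L^p$ equals $\dbar u$ for some $u$ with
$\|ue^{-\phi}\|_p\lesssim\|fe^{-\phi}\|_p$.
\item[(c)] $\lambda_q>0$ on $\LL(\phi)$.
\end{enumerate}
Dually, the basic estimate holds in every degree $j<q$ if and only if
$\lambda_q<0$ on $\LL(\phi)$.
\end{teor}

For functions there is a dichotomy, which needs no information on the other
degrees.

\begin{teor}\label{range}
The operator $\dbar$, acting on functions in $L^2_\phi$, has closed range if and
only if either $\lambda_1>0$ on all of $\LL(\phi)$ or $\lambda_1<0$ on all of
$\LL(\phi)$.
\end{teor}

In particular H\"ormander's hypothesis is necessary up to a bounded function.

\begin{coro}
The following are equivalent for a weight $\phi$.
\begin{enumerate}
\item[(a)] H\"ormander's estimate holds in every degree.
\item[(b)] $\dbar$ has closed range on functions, and $\F_\phi\ne\{0\}$.
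\item[(c)] The means of $H\phi$ over all sufficiently large balls are uniformly
positive definite.
\item[(d)] There is a weight $\psi$ with $\phi-\psi$ bounded and
$H\psi\ge\varepsilon I$.
\end{enumerate}
\end{coro}

Weights of indefinite signature appear naturally in sampling and interpolation.
Assume that $H\phi\ge\varepsilon I$. Let $W$ be a closed smooth complex
hypersurface, and put $\|F\|_W^2=\int_W|F|^2e^{-2\phi}$. Then $W$ is
\emph{sampling} if $\|F\|_W\simeq\|F\|_\phi$ on $\F_\phi$. It is
\emph{interpolating} if every holomorphic function on $W$ of finite norm extends
to an element of $\F_\phi$. We assume that $W$ is \emph{uniformly flat}: there is
an $r>0$ such that, in suitable unitary coordinates centred at any point of $W$,
the set $W\cap\{|z'|<r,\ |z_n|<r\}$ is a graph $z_n=g(z')$ over $\{|z'|<r\}$ with
$|\nabla g|\le1/4$. Let $T$ be an entire function that vanishes exactly on $W$,
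to first order. Let $\tau$ be the convolution of $\log|T|$ with a radial
mollifier of small support. Then $\tau$ is a weight.

Ortega-Cerd\`a, Schuster and Varolin \cite{OSV} proved two sufficient conditions.
The hypersurface is interpolating if its upper density satisfies $D^+(W)<1$,
which means that the means of $H(\phi-\tau)$ over large balls are uniformly
positive definite. It is sampling if all these means have an eigenvalue below a
fixed negative number. The question of necessity for $n\ge2$ was left open there
(see also \cite{PV}), and to our knowledge it has remained so.

\begin{teor}\label{hyper}
Let $\phi$ and $W$ be as above.
\begin{enumerate}
\item[(a)] $W$ is sampling if and only if $\lambda_1<0$ on $\LL(\phi-\tau)$.
\item[(b)] $W$ is interpolating and not sampling if and only if $D^+(W)<1$.
\item[(c)] If $\lambda_2<0$ on $\LL(\phi-\tau)$, then $W$ is both sampling and
interpolating.
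\end{enumerate}
\end{teor}

Thus the density condition is necessary for interpolation unless $W$ is also
sampling. That exception does occur when $n\ge2$.

\begin{example}
Let $W$ be the preimage in $\C^n$ of a smooth ample divisor in an abelian
variety. Then $H\tau$ is periodic and its mean $B$ is positive definite. For
$\phi=\varepsilon|z|^2$ we have $\LL(\phi-\tau)=\{\varepsilon I-B\}$. By (c), $W$
is interpolating for all small $\varepsilon$, although its density tends to
infinity as $\varepsilon\to0$.
\end{example}

\begin{remark}
We do not settle everything about a single degree. By Theorem~\ref{main}, the
basic estimate holds in degree $j$ if $\lambda_j>0$ on all of $\LL(\phi)$ or if
$\lambda_{j+1}<0$ on all of $\LL(\phi)$. Conversely, by
Proposition~\ref{necessary}, it forces each element of $\LL(\phi)$ to satisfy one
of the two inequalities. It is the same inequality for all elements if $\phi$ is
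plurisubharmonic or $j=0,n$, and also if $j=1,n-1$, by Theorem~\ref{range} and
duality. So the description is complete in each degree when $n\le3$. We do not
know whether this is so in the remaining cases. Nor do we describe all the
hypersurfaces that are both sampling and interpolating.
\end{remark}

The hard part of Theorem~\ref{main} is that (c) implies (a) when $q\ge2$. The
condition $\lambda_q>0$ is not convex, so averaging $\phi$ does not lead to a
pointwise hypothesis. A set of small volume remains on which the signature is
wrong. We show that this set carries few low eigenvalues, by a crude form of
Demailly's Morse inequalities \cite{Dem}. On the other hand, a single localized
obstruction can be turned into many by translations and exponentials. This step
is a finite and quantitative version of Joseph's proof of Bernstein's inequality
for the Weyl algebra, see \cite[Chapter~9]{Cou}. The two counts give an estimate
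with a Gaussian loss. Multipliers and the Fock kernel, as in \cite{OC}, then
remove the loss. On projective varieties, the analogous description of ampleness
by asymptotic cohomology is due to de Fernex, K\"uronya and Lazarsfeld
\cite{FKL}; for partial positivity see Totaro \cite{Tot}.

Section~\ref{forms} contains the properties of $\LL(\phi)$ and the localization
tools. In Section~\ref{multipliers} we use multipliers to break a closed form into
closed pieces with Gaussian decay. The three theorems are proved in
Section~\ref{estimates}.

\section{Asymptotic Levi forms}\label{forms}

We write $B_r=B(0,r)$. If $A$ is a Hermitian matrix, $A(z)$ is the Hermitian
quadratic function with Levi matrix $A$. Clearly $\LL(\phi+A(z))=\LL(\phi)+A$ and
$\LL(-\phi)=-\LL(\phi)$. The first lemma is well known.

\begin{lema}\label{gauge}
If $|H\phi|\le M$ in $B(a,2R)$, there is a holomorphic $h$ in $B(a,R)$ such that
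$|\phi-\Re h|\le CMR^2$ and $|\nabla(\phi-\Re h)|\le CMR$ there, with $C=C(n)$.
\end{lema}

\begin{proof}
By scaling we take $a=0$ and $M=R=1$. Poincar\'e's formula gives a bounded real
$1$-form $\omega$ in $B_2$ with $d\omega=i\partial\dbar\phi$. Its $(0,1)$ part is
$\dbar$-closed, so it equals $\dbar v$ with $v$ bounded in $B_{3/2}$. Then
$\phi-2\Im v$ is pluriharmonic. Finally $\Im v$ is bounded and has bounded
Laplacian, so its gradient is bounded in $B_1$.
\end{proof}

\begin{lema}\label{blow}
Let $a_k\in\C^n$ and $R_k\to\infty$. Take $h_k$ from Lemma~\ref{gauge} for
$B(a_k,2R_k)$, and put
\[
\Phi_k(z)=R_k^{-2}(\phi-\Re h_k)(a_k+R_kz).
\]
A subsequence converges uniformly in $B_2$ to a Lipschitz function $\Phi$. The
matrix $H\Phi$ is bounded, and $H\Phi(x)\in\LL(\phi)$ for almost every $x$.
Moreover $\LL(\phi)$ is compact.
\end{lema}

\begin{proof}
The subsequence exists by the Arzel\`a--Ascoli theorem, and
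$H\Phi_k=H\phi(a_k+R_k\,\cdot)$ tends to $H\Phi$ weak$^*$ in $L^\infty$. Let $x$ be
a Lebesgue point of $H\Phi$. Then $H\Phi(x+s\,\cdot)\to H\Phi(x)$ in $L^1(B_1)$ as
$s\to0$. For fixed small $s$, $H\Phi(x+s\,\cdot)$ is the weak$^*$ limit of
$H\phi(a_k+R_kx+sR_k\,\cdot)$. The weak$^*$ topology is metrizable on bounded
sets, so a diagonal sequence shows that $H\Phi(x)\in\LL(\phi)$. The same argument
shows that the bounded set $\LL(\phi)$ is closed.
\end{proof}

From now on $(\cdot,\cdot)$ and $\|\cdot\|$ refer to the unweighted $L^2$ space,
and $\vartheta$ is the formal adjoint of $\dbar$ in it. Put
\[
\dbar_\phi=e^{-\phi}\,\dbar\, e^{\phi},\qquad
Q_\phi(u)=\|\dbar_\phi u\|^2+\|\dbar_\phi^*u\|^2,
\]
and let $\Box_\phi$ be the self-adjoint operator of the form $Q_\phi$. The basic
estimate reads $Q_\phi(u)\ge c\|u\|^2$. Test forms are dense in the domain of
$Q_\phi$, as one sees by cutting off and mollifying. By the usual Hilbert space
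argument, the basic estimate in degree $j\ge1$ is therefore equivalent to
H\"ormander's estimate in degree $j$ together with closed range of $\dbar$ on
$(0,j)$-forms. For $j=0$ it says that $\dbar$ is injective with closed range. It
follows that the basic estimate survives bounded changes of $\phi$. It also
follows that \emph{the two estimates are equivalent when they are required for
all $j\ge q$}. The conjugate-linear Hodge star shows that the basic estimate for
$\phi$ in degree $j$ is equivalent to that for $-\phi$ in degree $n-j$. So the
last sentence of Theorem~\ref{main} follows from the rest.

Let $\pi$ be the spectral projection of $\Box_\phi$ in degree $j$ for the interval
$[0,c)$. Let $\alpha,\beta$ be compactly supported $L^2$ forms with
$\dbar\alpha,\vartheta\beta\in L^2$. Then
\begin{equation}\label{hodge}
\pi(e^{-\phi}\alpha)=0\quad\Longrightarrow\quad
|(\alpha,\beta)|\le c^{-1/2}\bigl(\|\dbar\alpha\|_\phi\|\beta\|_{-\phi}
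+\|\alpha\|_\phi\|\vartheta\beta\|_{-\phi}\bigr).
\end{equation}
Indeed, split $u=e^{-\phi}\alpha$ as $u_1+u_2$, with $u_1\in\ker\dbar_\phi$ and
$u_2\perp\ker\dbar_\phi$. Both terms lie in $\ker\pi$. Hence
$\|u_2\|\le c^{-1/2}\|\dbar_\phi u\|$, and $u_1=\dbar_\phi w$ with
$w=\dbar_\phi^*\Box_\phi^{-1}u_1$ and $\|w\|\le c^{-1/2}\|u\|$. Pairing with
$e^\phi\beta$ gives \eqref{hodge}.

For $\phi=A(z)=\sum\lambda_i|z_i|^2$ and $Z_i=\partial/\partial\bar z_i+\lambda_iz_i$
one has
\[
Q_A(u)=\sum_J\Bigl(\sum_{i\in J}\|Z_i^*u_J\|^2+\sum_{i\notin J}\|Z_iu_J\|^2\Bigr),
\qquad \|Z_i^*v\|^2=\|Z_iv\|^2+2\lambda_i\|v\|^2 .
\]
A multi-index of length $j\ge1$ contains some $i\ge j$, so in degree $j$
\begin{equation}\label{model}
Q_A(u)\ge2\lambda_j(A)\|u\|^2 .
\end{equation}
If instead $\lambda_j<0<\lambda_{j+1}$, then $Q_A$ vanishes on
\begin{equation}\label{gauss}
u_A=e^{-\sum|\lambda_i||z_i|^2}\,d\bar z_1\wedge\dots\wedge d\bar z_j .
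\end{equation}

We will localize in two ways. Given $L\ge1$, take real functions $\chi_\nu$ with
$\sum\chi_\nu^2=1$ and $\sum|\nabla\chi_\nu|^2\le CL^{-2}$, supported in balls
$B(a_\nu,L)$ centred on a lattice of mesh $L/\sqrt{2n}$. When we expand
$\sum Q_\phi(\chi_\nu u)$ the cross terms cancel, and so
\begin{equation}\label{ims}
Q_\phi(u)\ge\sum_\nu Q_\phi(\chi_\nu u)-CL^{-2}\|u\|^2 .
\end{equation}
Next suppose that $|H\psi-H\phi|\le t$ in $B(a,2L)$, and apply Lemma~\ref{gauge} to
$\psi-\phi$. Since $\dbar\Re h=-i\dbar\Im h$, we get for $u$ supported in $B(a,L)$
\begin{equation}\label{compare}
\bigl|Q_\psi(u)^{1/2}-Q_\phi(e^{-i\Im h}u)^{1/2}\bigr|\le CtL\|u\| .
\end{equation}
Choosing first $L$ large and then $t$ small in \eqref{ims} and \eqref{compare}, we
obtain:

\begin{lema}\label{stable}
For each $c>0$ there are $L$ and $t>0$ with the following property. Let
$U\subset\C^n$, and assume that $Q_\phi(u)\ge c\|u\|^2$ for the $(0,j)$-forms
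supported in any ball of radius $L$ that meets $U$. If $|H\psi-H\phi|\le t$, then
$Q_\psi(u)\ge\frac c2\|u\|^2$ for all test $(0,j)$-forms supported in $U$.
\end{lema}

The same two formulas bound the number of low eigenvalues.

\begin{lema}\label{count}
Let $\Theta$ be a weight with $|H\Theta|\le M$ and with $H\Theta$ constant outside a
ball. Let $j\ge1$, $c>0$, and assume that $E=\{\lambda_j(H\Theta)\le c\}$ is compact.
Let $r_k$ be the rank of the spectral projection of $\Box_{k\Theta}$ in degree $j$
for $[0,1)$. Then
\[
\limsup_{k\to\infty}r_k/k^n\le C(n,M,c)\,|E| .
\]
\end{lema}

\begin{proof}
Put $\theta(z)=k\Theta(z/\sqrt k)$, so that $\Box_{k\Theta}$ is unitarily equivalent
to $k\Box_\theta$. Fix $L$ such that $CL^{-2}\le c/2$ in \eqref{ims}. The oscillation
of $H\theta$ on balls of radius $2L$ tends to zero uniformly as $k\to\infty$. If
$a_\nu\notin\sqrt kE$, then \eqref{model} and \eqref{compare} give
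$Q_\theta(\chi_\nu u)\ge\frac32c\|\chi_\nu u\|^2$ for large $k$.

For the remaining $\nu$ we compare $\theta$ with the zero weight, for which
$Q_0(w)=\frac14\|\nabla w\|^2$. With $w=e^{-i\Im h}\chi_\nu u$ this gives
$Q_\theta(\chi_\nu u)^{1/2}\ge\frac12\|\nabla w\|-CML\|w\|$. The same lower bound
as before thus holds if $w$ is orthogonal to a fixed number of Dirichlet
eigenforms of the Laplacian in $B(a_\nu,L)$. Since $E$ is compact, there are at
most $(C|E|+o(1))k^n$ such $\nu$. By \eqref{ims}, $Q_\theta(u)\ge c\|u\|^2$ on a
subspace of codimension at most $(C(n,M,c)|E|+o(1))k^n$. The min-max principle
finishes the proof.
\end{proof}

\section{The multipliers}\label{multipliers}

We only need multipliers for a Gaussian weight in one variable, and these are
explicit.

\begin{lema}\label{sigma}
For each $t>0$ there are entire functions $s_1,s_2$ in $\C$ with
\[
|s_1|+|s_2|\simeq e^{t|z|^2},\qquad |s_1s_2'-s_2s_1'|\lesssim e^{2t|z|^2}.
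\]
\end{lema}

\begin{proof}
Let $s_1$ be the Weierstrass $\sigma$-function of the square lattice of mesh
$\sqrt{\pi/2t}$. Then $|s_1|e^{-t|z|^2}$ is doubly periodic and vanishes only on the
lattice. Take $s_2(z)=s_1(z-w)e^{2t\bar wz}$ with $w$ outside the lattice. This
gives the first estimate. For any $\zeta$, the functions
$s_i(z)e^{-2t\bar\zeta z+t|\zeta|^2}$ are uniformly bounded in the unit disk
centred at $\zeta$. Cauchy's inequalities bound their Wronskian at $\zeta$, and this
is the second estimate.
\end{proof}

A partition of unity does not preserve closed forms. The next result is a
substitute that does, provided that the equation can be solved one degree higher.

\begin{prop}\label{pieces}
Let $1\le j\le n$ and $t>0$. If $j<n$, assume that H\"ormander's estimate holds in
degree $j+1$ for all the weights $\phi-\sum t_i|z_i|^2$ with $t_i\in\{0,t,2t\}$.
Then every closed $(0,j)$-form $f\in L^2_\phi$ can be written as
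$f=\int_{\C^n}f_\zeta\,dm(\zeta)$, where each $f_\zeta$ is closed and
\[
\int_{\C^n}\|f_\zeta\|^2_{\phi-\frac34t|z-\zeta|^2}\,dm(\zeta)\lesssim\|f\|_\phi^2 .
\]
\end{prop}

\begin{proof}
Regard $s_1,s_2$ as functions of $z_1$, and put $|s|^2=|s_1|^2+|s_2|^2$ and
$\omega=(\bar s_1d\bar s_2-\bar s_2d\bar s_1)/|s|^4$. Then
\[
\dbar(\bar s_1/|s|^2)=-s_2\omega,\qquad \dbar(\bar s_2/|s|^2)=s_1\omega,\qquad
|\omega|\lesssim e^{-2t|z_1|^2}.
\]
The form $\omega\wedge f$ is closed, so it equals $\dbar v$ with
$\|v\|_{\phi-2t|z_1|^2}\lesssim\|f\|_\phi$. If $j=n$ we take $v=0$. The forms
\[
f_1=\bar s_1f/|s|^2+s_2v,\qquad f_2=\bar s_2f/|s|^2-s_1v
\]
are closed. They satisfy $f=s_1f_1+s_2f_2$ and
$\|f_i\|_{\phi-t|z_1|^2}\lesssim\|f\|_\phi$. We repeat the argument in the other
variables and obtain
\[
f=\sum_SS\,g_S,\qquad \dbar g_S=0,\qquad \|g_S\|_{\phi-t|z|^2}\lesssim\|f\|_\phi,
\]
where $S$ runs over the $2^n$ products $s_{i_1}(z_1)\cdots s_{i_n}(z_n)$.

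Since $|S|\lesssim e^{t|z|^2}$, it is reproduced by the Fock kernel:
\[
S(z)=\Bigl(\frac{2t}\pi\Bigr)^n\int S(\zeta)\,e^{2t\bar\zeta\cdot z-2t|\zeta|^2}\,dm(\zeta).
\]
The integrand is $O(e^{t|z|^2-t|z-\zeta|^2})$. We therefore take
\[
f_\zeta(z)=\Bigl(\frac{2t}\pi\Bigr)^ne^{2t\bar\zeta\cdot z-2t|\zeta|^2}\sum_SS(\zeta)g_S(z).
\]
Then $|f_\zeta|e^{-\phi}\lesssim e^{-t|z-\zeta|^2}\sum_S|g_S|e^{-\phi+t|z|^2}$, and the
estimate follows from Fubini's theorem.
\end{proof}

\section{The $\dbar$-estimates}\label{estimates}

We begin with the necessity in Theorem~\ref{main}. We then prove an estimate with
a loss and deduce the sufficiency from it. The last two subsections deal with
closed range and with hypersurfaces.

\subsection{The necessary condition}

\begin{prop}\label{necessary}
If the basic estimate holds in degree $j$, where $0\le j\le n$, then no
$A\in\LL(\phi)$ satisfies $\lambda_j(A)\le0\le\lambda_{j+1}(A)$.
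\end{prop}

\begin{proof}
Suppose that $A$ does. By Lemma~\ref{stable} we may add a small Hermitian quadratic
function to $\phi$, and so assume that $\lambda_j(A)<0<\lambda_{j+1}(A)$. Apply
Lemma~\ref{blow} to a sequence that defines $A$. The limit differs from $A(z)$ by a
pluriharmonic function in $B_1$. So there are holomorphic functions $h_k$ with
\[
|\phi(a_k+z)-\Re h_k(z)-A(z)|\le\varepsilon_kR_k^2\quad\text{for }|z|<R_k/2,
\qquad\varepsilon_k\to0 .
\]
We translate $a_k$ to the origin. Take $\chi\in C_c^\infty(B_{1/2})$ real and equal
to one in $B_{1/4}$, and with $u_A$ as in \eqref{gauss} put
\[
\alpha=\chi(z/R_k)\,e^{h_k+A(z)}u_A,\qquad
\beta=\chi(z/R_k)\,e^{-\bar h_k-A(z)}u_A .
\]
Then $(\alpha,\beta)\to\|u_A\|^2>0$, and $\|\alpha\|_\phi$, $\|\beta\|_{-\phi}$ are
$O(e^{\varepsilon_kR_k^2})$. In $\dbar\alpha$ and $\vartheta\beta$ only the derivatives
of $\chi$ remain. Their norms are therefore $O(e^{(\varepsilon_k-b)R_k^2})$ for some
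$b>0$. This contradicts \eqref{hodge}, in which we may take $\pi=0$.
\end{proof}

If $\lambda_q(A)\le0$, the largest $j$ with $\lambda_j(A)\le0$ satisfies $j\ge q$ and
$\lambda_{j+1}(A)>0$. Hence (a) implies (c) in Theorem~\ref{main}.

\subsection{An estimate with a Gaussian loss}

\begin{prop}\label{loss}
Let $\psi$ be a weight and $1\le j\le n$, and assume that $\lambda_j>0$ on
$\LL(\psi)$. Given $\delta,\eta>0$ there is a constant $C$ such that
\[
|(\alpha,\beta)|\le\|\alpha\|_{\psi-\delta|z-\zeta|^2}
\Bigl(\eta\|\beta\|_{-\psi-\delta|z-\zeta|^2}
+C\|\vartheta\beta\|_{-\psi-\delta|z-\zeta|^2}\Bigr)
\]
for all $\zeta\in\C^n$, all closed $(0,j)$-forms $\alpha$ and all test $(0,j)$-forms
$\beta$.
\end{prop}

The constant is unchanged if we add $\Re h$ to $\psi$, with $h$ entire. To see this,
replace $\alpha,\beta$ by $e^h\alpha$, $e^{-\bar h}\beta$.

\begin{proof}
Assume that the statement fails. For each integer $k$ it then fails with
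$C=e^{k^2}$, for some $\zeta_k,\alpha,\beta$. We normalize the norms of $\alpha$ and
$\beta$ in the statement to be one. Then $\eta<|(\alpha,\beta)|\le1$, and the norm of
$\vartheta\beta$ is at most $e^{-k^2}$.

\emph{Step 1: rescaling.} Apply Lemma~\ref{blow} to $\psi$, with centres $\zeta_k$ and
radii $\sqrt k$. Along a subsequence, to which we restrict $k$, we get $\Psi_k\to\Psi$.
For some $c\in(0,1)$ we have $\lambda_j(H\Psi)\ge2c$ almost everywhere. Take
$\chi\in C_c^\infty(B_{1/4})$ with $0\le\chi\le1$ and $\chi=1$ in $B_{1/8}$. Define,
coefficient by coefficient,
\[
\alpha_k(z)=k^{n/2}\chi(z)\,(e^{-h_k}\alpha)(\zeta_k+\sqrt kz),\qquad
\beta_k(z)=k^{n/2}\chi(z)\,(e^{\bar h_k}\beta)(\zeta_k+\sqrt kz).
\]
Where $\chi\ne1$, the Gaussian factors in the original norms are at least
$e^{\delta k/64}$. So, with $\gamma=\delta/100$ and $k$ large,
\begin{equation}\label{pair}
\begin{gathered}
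|(\alpha_k,\beta_k)|\ge\eta/2,\qquad
\|\alpha_k\|_{k\Psi_k},\ \|\beta_k\|_{-k\Psi_k}\le1,\\
\|\dbar\alpha_k\|_{k\Psi_k},\ \|\vartheta\beta_k\|_{-k\Psi_k}\le e^{-\gamma k}.
\end{gathered}
\end{equation}
Let $\Lambda$ be the Lipschitz constant of $\Psi$. We fix $\ell\in(0,1/12)$ with
$(4\Lambda+6)\ell\le\gamma/2$.

\emph{Step 2: a smooth weight with few low eigenvalues.} Let $\Psi^\varepsilon$ be a
mollification of $\Psi$. Take $\chi_1\in C_c^\infty(B_1)$ equal to one in $B_{3/4}$.
The matrices $H(\chi_1\Psi^\varepsilon)$ are bounded by some $M_1$ independent of
$\varepsilon$. Let $g$ be smooth and convex, with $g=0$ on $[0,1/4]$,
$g'\ge M_1+2$ on $[9/16,\infty)$, and $g$ affine on $[1,\infty)$. Put
\[
\Theta=\chi_1\Psi^\varepsilon+g(|z|^2).
\]
Then $\Theta=\Psi^\varepsilon$ in $B_{1/2}$, and $H\Theta$ is bounded independently of
$\varepsilon$. Also $H\Theta\ge H\Psi^\varepsilon$ in $B_{3/4}$ and $H\Theta\ge2I$
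elsewhere. Since $H\Psi^\varepsilon\to H\Psi$ almost everywhere, the volume of
$\{\lambda_j(H\Theta)\le c\}$ tends to zero with $\varepsilon$.

Let $\pi$ be the spectral projection of $\Box_{k\Theta}$ in degree $j$ for $[0,1)$, and
let $r$ be its rank. By Lemma~\ref{count} we can fix $\varepsilon$ so small that, for all
large $k$,
\begin{equation}\label{few}
r<m^n,\quad\text{where } m=\Bigl\lfloor\frac{\ell^2k}{2\pi n}\Bigr\rfloor,
\qquad\text{and}\qquad|\Theta-\Psi_k|\le\ell\ \text{ in }B_{1/2}.
\end{equation}
We write $\Pi\alpha=\pi(e^{-k\Theta}\alpha)$.

\emph{Step 3: translations and exponentials.} Let $\Gamma$ be the set of the $m^{2n}$
points $x=(a,b)\in\R^n\times\R^n$ whose coordinates belong to
$\sqrt{2\pi/(mk)}\,\{0,1,\dots,m-1\}$. They satisfy $|a|,|b|\le\ell$. Put
\[
U_x\alpha(z)=e^{ik\,b\cdot z}\alpha(z-a).
\]
The operators $U_x^{\pm1}$ commute with $\dbar$, and their adjoints commute with
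$\vartheta$. Each of them moves supports by at most $\ell$. While the supports stay in
$B_{1/2}$, each multiplies the norms $\|\cdot\|_{\pm k\Theta}$ by at most
$e^{(\Lambda+1)\ell k}$. For $y=(a',b')$ we have
\[
U_xU_yU_x^{-1}=e(x,y)U_y,\qquad e(x,y)=e^{ik(b\cdot a'-a\cdot b')}.
\]
As $y$ runs over $\Gamma$, the functions $e(\cdot,y)$ are the distinct characters of
$(\Z/m\Z)^{2n}$. By orthogonality, any $X=\sum_{y\in\Gamma}c_yU_y$ satisfies
\begin{equation}\label{average}
c_yU_y=m^{-2n}\sum_{x\in\Gamma}\overline{e(x,y)}\,U_xXU_x^{-1}.
\end{equation}

Put $\alpha^x=U_x^{-1}\alpha_k$. Among the vectors $\Pi\alpha^x$ choose a basis
$\Pi\alpha^{x_1},\dots,\Pi\alpha^{x_s}$ of their span with determinant of maximal
modulus. Then $s\le r$, and by Cramer's rule
\[
\Pi\alpha^x=\sum_{i\le s}d_{x,i}\,\Pi\alpha^{x_i},\qquad|d_{x,i}|\le1 .
\]
The equations $\Pi(X\alpha^{x_i})=0$, $i\le s$, impose at most $r^2$ linear conditions
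on the coefficients $c_y$. By \eqref{few} they have a non-trivial solution. We normalize
it by $\max|c_y|=1$, and fix a $y$ with $|c_y|=1$. Put
$\beta^x=(U_y^{-1}U_x)^*\beta_k$. Multiplying \eqref{average} on the left by $U_y^{-1}$
we get
\[
|(\alpha_k,\beta_k)|\le\max_{x\in\Gamma}|(X\alpha^x,\beta^x)|.
\]
Now
\[
(X\alpha^x,\beta^x)=\Bigl(\alpha^x-\sum_id_{x,i}\alpha^{x_i},\,X^*\beta^x\Bigr)
+\sum_id_{x,i}\,(X\alpha^{x_i},\beta^x).
\]
In each pairing on the right the first entry is annihilated by $\Pi$, so \eqref{hodge}
applies with the weight $k\Theta$ and $c=1$. The two entries are combinations of at most
$m^{2n}$ forms, with coefficients of modulus at most one. These forms come from
$\alpha_k$ and $\beta_k$ by four of our operators in all, and they are supported in
$B_{1/2}$. By \eqref{pair} and \eqref{few}, for some $N=N(n)$,
\[
\eta/2\le Ck^N\,e^{4(\Lambda+1)\ell k}\,e^{2\ell k}\,e^{-\gamma k}\le Ck^Ne^{-\gamma k/2}.
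\]
This is false for large $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We prove that (c) implies H\"ormander's estimate in degree $j\ge q$. We use descending
induction on $j$, for all weights that satisfy (c) at once. Fix $t>0$ with
$\lambda_q>2t$ on $\LL(\phi)$. The weights that appear in Proposition~\ref{pieces} then
satisfy (c), so that proposition applies, by the induction hypothesis if $j<n$.

Let $f\in L^2_\phi$ be a closed $(0,j)$-form, decomposed as $f=\int f_\zeta\,dm(\zeta)$,
and let $\beta$ be a test form. We apply Proposition~\ref{loss} to $f_\zeta$, with
$\psi=\phi-\frac t2|z-\zeta|^2$ and $\delta=t/4$. These weights differ from each other by
pluriharmonic functions, so the constant is independent of $\zeta$. We obtain
\[
|(f_\zeta,\beta)|\le\|f_\zeta\|_{\phi-\frac34t|z-\zeta|^2}
\Bigl(\eta\bigl\|\beta e^{\phi-\frac t4|z-\zeta|^2}\bigr\|
+C_\eta\bigl\|(\vartheta\beta)e^{\phi-\frac t4|z-\zeta|^2}\bigr\|\Bigr).
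\]
We integrate in $\zeta$ and use the Cauchy--Schwarz inequality. For small $\eta$ the
result is
\[
|(f,\beta)|\le\|f\|_\phi\bigl(\tfrac12\|\beta\|_{-\phi}+C\|\vartheta\beta\|_{-\phi}\bigr).
\]
By the Hahn--Banach theorem $f=\dbar u+f'$, with $\|u\|_\phi\le C\|f\|_\phi$ and
$\|f'\|_\phi\le\frac12\|f\|_\phi$. The form $f'$ is closed, so we can iterate and sum a
geometric series. This proves (a).

Clearly (b) implies (a). The converse is the standard argument of Combes and Thomas
\cite{CT}. Mollifying at unit scale changes $\phi$ by a bounded function, so we may
assume that all derivatives of $H\phi$ are bounded. Fix $j\ge q$, and let
$N=\Box_\phi^{-1}$ in degree $j$. Let $g$ be real and bounded, with small gradient. If
$v=Nf$, then
\[
\Re(f,e^{2g}v)=Q_\phi(e^gv)-\bigl\||\dbar g|\,e^gv\bigr\|^2\gtrsim\|e^gv\|^2 .
\]
Thus $e^gNe^{-g}$ is uniformly bounded, and the $L^2$ norm of $N$ between two unit balls
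decays exponentially with their distance. By Lemma~\ref{gauge}, after conjugation by a
unimodular function, $\Box_\phi$ is equal in each unit ball to $-\Delta/4$ plus lower
order terms with uniformly smooth coefficients. Interior elliptic estimates then bound
the kernels of $\dbar_\phi^*N$ and of $N\dbar_\phi^*$ by
$C|z-w|^{1-2n}e^{-\varepsilon|z-w|}$. Both operators are therefore bounded in every
$L^p$. For test forms we have
\[
v=\dbar_\phi(\dbar_\phi^*Nv)+N\dbar_\phi^*(\dbar_\phi v).
\]
By mollification this extends to compactly supported $v\in L^1$ with
$\dbar_\phi v\in L^1$. Take $v=\chi(z/R)fe^{-\phi}$, with $f$ as in (b) and $\chi$ a
cutoff equal to one near the origin. As $R\to\infty$ the last term tends to zero locally.
So $u=e^\phi\dbar_\phi^*N(fe^{-\phi})$ is the required solution. \qed

\subsection{Closed range}

The sufficiency in Theorem~\ref{range} is contained in Theorem~\ref{main}. For the
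necessity let $P$ be the orthogonal projection of $L^2_\phi$ onto $\F_\phi$, and assume
that
\begin{equation}\label{closed}
\|u-Pu\|_\phi\le C_0\|\dbar u\|_\phi .
\end{equation}
If $\F_\phi=\{0\}$, this is the basic estimate in degree zero, and $\lambda_1<0$ on
$\LL(\phi)$ by Proposition~\ref{necessary}. So we assume that $\F_\phi\ne\{0\}$, and we
prove that $\lambda_1>0$ on $\LL(\phi)$.

Let $K$ be the Bergman kernel, $K_\zeta=K(\cdot,\zeta)$ and
$\rho(z)=K(z,z)e^{-2\phi(z)}$. By Lemma~\ref{gauge} and the mean value property,
$|F(\zeta)|e^{-\phi(\zeta)}$ is bounded by the $L^2_\phi$ norm of $F$ in $B(\zeta,1)$,
for any holomorphic $F$. In particular $\rho\lesssim1$. We will use twice the following
consequence of the sub-mean value inequality:
\begin{equation}\label{submean}
w\le C_1,\quad\Delta w\ge-C_1,\quad w(\zeta)\ge-C_1
\quad\Longrightarrow\quad\int_{B(\zeta,r)}|w|\le C(C_1,r).
\end{equation}

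We first show that $\rho$ is not small on any large ball. Take $L$ and $t$ from
Lemma~\ref{stable} with $c=1/(4C_0^2)$, and let $G=\{\rho\ge1/(4|B_L|)\}$. Suppose that
$u$ is supported in a ball $B$ of radius $L$ that misses $G$. Then
$\|Pu\|_\phi^2\le\|u\|_\phi^2\int_B\rho\le\frac14\|u\|_\phi^2$, and so
$\|u\|_\phi\le2C_0\|\dbar u\|_\phi$ by \eqref{closed}. If $G$ were empty,
Lemma~\ref{stable} would give $\F_\phi=\{0\}$. So $G$ is not empty.

Let $a$ be a point at a large distance $R$ from $G$, and let $\zeta\in G$ be a nearest
point. By Lemma~\ref{stable},
\[
\|u\|_{\phi+t|z-a|^2}\lesssim\|\dbar u\|_{\phi+t|z-a|^2}
\qquad\text{for }u\in C_c^\infty(B(a,R-2L)).
\]
We apply this to $u=\chi F$. Here $F=K_\zeta/\|K_\zeta\|_\phi$, and $\chi$ is a cutoff
with bounded gradient that equals one in $B(a,R-2L-1)$. We get
\[
\int_{B(a,R-2L-2)}|F|^2e^{-2\phi}\lesssim e^{-2tR}.
\]
The domain of integration contains a unit ball at bounded distance from $\zeta$. By
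Jensen's inequality, the mean of $w=\log|F|-\phi$ on that ball is at most $C-tR$. But $w$
satisfies the hypotheses of \eqref{submean}, because $\zeta\in G$. Hence $R$ is bounded.
Now \eqref{submean} for $w=\log\rho$, together with Jensen's inequality, gives, uniformly
in $a\in\C^n$,
\begin{equation}\label{dense}
\int_{B(a,1)}|\log\rho|\lesssim1,\qquad\int_{B(a,1)}\rho\gtrsim1 .
\end{equation}

Next we bound the Bergman metric from below. If $g$ is real, bounded and $1$-Lipschitz,
\eqref{closed} gives $\|(1-P)gP\|\lesssim1$. The same is true for the adjoint, so
$\|gP-Pg\|\lesssim1$. By the local bound for point evaluations, $K_\zeta=P\mu$ for some
$\mu$ supported in $B(\zeta,1)$ with $\|\mu\|_\phi\lesssim e^{\phi(\zeta)}$. Taking
$g=\min(|z-\zeta|,s)$ and letting $s\to\infty$, we find that
\[
\bigl\||z-\zeta|K_\zeta\bigr\|_\phi\lesssim e^{\phi(\zeta)} .
\]
For a unit vector $v$, the function $F=\langle z-\zeta,v\rangle K_\zeta$ vanishes at
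$\zeta$, and $\partial_vF(\zeta)=K(\zeta,\zeta)$. Where $K(\zeta,\zeta)>0$, the extremal
property of the Bergman metric gives
\[
\partial_v\dbar_v\log K(\zeta,\zeta)\ge
\frac{|\partial_vF(\zeta)|^2}{K(\zeta,\zeta)\|F\|_\phi^2}\gtrsim\rho(\zeta).
\]
Since $\log K(z,z)=2\phi+\log\rho$ is plurisubharmonic, it follows that
\[
2H\phi+H\log\rho\ge c\rho I
\]
in the sense of distributions. Let $a_k,R_k$ define $A\in\LL(\phi)$. We test this
inequality against $R_k^{-2n}\chi((z-a_k)/R_k)$, where $\chi\in C_c^\infty(B_1)$ is
non-negative with integral one. By \eqref{dense}, the term $H\log\rho$ contributes
$O(R_k^{-2})$ and the right-hand side stays bounded below. So $A$ is positive definite.
This proves Theorem~\ref{range}. \qed

\begin{proof}[Proof of the Corollary]
Conditions (a) and (b) are both equivalent to $\lambda_1>0$ on $\LL(\phi)$. For (a) this is
Theorem~\ref{main}. For (b) it follows from Theorem~\ref{range}, since under closed range
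$\F_\phi=\{0\}$ is the basic estimate in degree zero. Suppose that $\lambda_1\ge c>0$ on
$\LL(\phi)$. Then every limit in Lemma~\ref{blow} has $H\Phi\ge cI$ almost everywhere, and
(c) follows by compactness. If (c) holds, the mean of $\phi$ over balls of a large fixed
radius is a weight as in (d). Finally (d) implies (a) by H\"ormander's theorem.
\end{proof}

\subsection{Hypersurfaces}

Put $\psi=\phi-\tau$. In a chart where $W$ is the graph of $g$, the function
$\log|T|-\log|z_n-g(z')|$ is pluriharmonic, so it is unchanged by the convolution. This
shows that $H\tau$ is bounded and that $T$ is a multiplier for $\tau$:
\[
|T|e^{-\tau}\simeq\min(1,\dist(z,W)).
\]
In particular $\|Tu\|_\phi\lesssim\|u\|_\psi$.

We cover $\C^n$ by balls $U_\nu$ of a small fixed radius whose doubles have bounded
overlap, with a subordinate partition of unity $\chi_\nu$ with bounded gradients. By
Lemma~\ref{gauge} and the graph charts, three local operations on holomorphic functions
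are uniformly bounded if we allow the ball to shrink. They are restriction to $W$,
extension from $W$, and division by $T$ of a function that vanishes on $W$, the last one
from $L^2_\phi$ to $L^2_\psi$. We draw two conclusions.

(i) Let $F_0$ be holomorphic on $W$ with finite norm. Take local extensions $F_\nu$ to
$2U_\nu$, with $F_\nu=0$ if that ball misses $W$. Then $\widetilde F=\sum\chi_\nu F_\nu$
equals $F_0$ on $W$. Moreover $\dbar\widetilde F=Tf$, where
$f=\sum_\nu\dbar\chi_\nu\,(F_\nu-F_\mu)/T$ in $U_\mu$. The form $f$ is smooth and closed,
and
\[
\|\widetilde F\|_\phi+\|f\|_\psi\lesssim\|F_0\|_W .
\]

(ii) Let $f\in L^2_\psi$ be a closed $(0,1)$-form, and let $v\in L^2_\phi$ satisfy
$\dbar v=Tf$. Take local solutions of $\dbar u_\nu=f$ in $2U_\nu$ with uniform estimates.
The holomorphic functions $v-Tu_\nu$ agree on $W$. They define a trace $v|_W$, which is
the ordinary restriction when $f$ is smooth, and
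$\|v|_W\|_W\lesssim\|v\|_\phi+\|f\|_\psi$. If $v|_W=0$, then $u=v/T=u_\nu+(v-Tu_\nu)/T$
satisfies
\[
\dbar u=f,\qquad\|u\|_\psi\lesssim\|v\|_\phi+\|f\|_\psi .
\]

\begin{lema}\label{dictionary}
The hypersurface $W$ is sampling if and only if the basic estimate holds for $\psi$ in
degree zero. It is interpolating if and only if H\"ormander's estimate holds for $\psi$ in
degree one.
\end{lema}

\begin{proof}
Assume the basic estimate in degree zero, and let $F\in\F_\phi$. Apply (i) to $F|_W$ and
(ii) to $v=\widetilde F-F$. Then $u=v/T\in L^2_\psi$ satisfies
$\|u\|_\psi\lesssim\|f\|_\psi\lesssim\|F\|_W$. Since $F=\widetilde F-Tu$, we get
$\|F\|_\phi\lesssim\|F\|_W$.

Conversely let $W$ be sampling, $u\in C_c^\infty$ and $f=\dbar u$. H\"ormander's theorem
gives $v$ with $\dbar v=Tf$ and $\|v\|_\phi\lesssim\|f\|_\psi$. The entire function $v-Tu$
has the same trace as $v$, so its norm is $O(\|f\|_\psi)$. Hence
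$\|Tu\|_\phi\lesssim\|f\|_\psi$, and (ii) applied to $Tu$ gives
$\|u\|_\psi\lesssim\|f\|_\psi$.

If H\"ormander's estimate holds in degree one, we solve $\dbar u=f$ with $f$ as in (i).
Then $\widetilde F-Tu$ extends $F_0$.

Conversely let $W$ be interpolating, and let $f\in L^2_\psi$ be closed. We solve
$\dbar v=Tf$ by H\"ormander's theorem. We subtract from $v$ an entire extension of $v|_W$,
whose norm is controlled by the open mapping theorem. By (ii) we can then divide by $T$.
\end{proof}

Parts (a) and (c) of Theorem~\ref{hyper} now follow from Theorem~\ref{main}. By the
Corollary, $D^+(W)<1$ is equivalent to $\lambda_1>0$ on $\LL(\psi)$. In that case $W$ is
interpolating by Theorem~\ref{main}, and it is not sampling by (a). Conversely, if $W$ is
interpolating, then $\dbar$ has closed range on the functions of $L^2_\psi$. If $W$ is not
sampling, (a) excludes the second alternative of Theorem~\ref{range}. So $\lambda_1>0$ on
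$\LL(\psi)$, which proves (b). \qed

\end{document}
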